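\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\fc}{\mathfrak c}
\newcommand{\CF}{\mathcal F}
\newcommand{\CO}{\mathcal O}
\newcommand{\CW}{\mathcal W}
\newcommand{\bs}{\backslash}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Uniform bounds for Bessel functions]{Uniform Bounds for Bessel Functions and Kloosterman Integrals on Split Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove one bound for the Bessel functions of all tempered generic representations of a split reductive group over any local field of characteristic zero. It saves a power of the argument and a power of the size of the representation, with a constant depending only on the group. For $\GL(n)$ the saving in the argument has order $1/n$, and this order is best possible. The proof replaces the supremum over the tempered dual by a single convolution operator on a Borel subgroup, built from the geometric crystal of Berenstein and Kazhdan.
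\end{abstract}

\maketitle
\tableofcontents

\section{Introduction, Background and History}

For a fixed order $\nu$, the classical Bessel function $J_\nu(x)$ decays like $x^{-1/2}$, but the constant in this estimate grows with $\nu$. An estimate in which both variables are free is that of Landau \cite{La00}:
\begin{equation}\label{landau}
|J_\nu(x)|\ll \max(\nu,x)^{-1/3}\qquad(\nu,x>0).
\end{equation}
In the Petersson and Kuznetsov formulas, the order is the parameter of a representation of $\GL_2(\mathbb R)$ and is summed over. Families of automorphic forms therefore call for estimates of this second kind.

Every irreducible generic representation $\pi$ of a split reductive group $G$ over a local field has a Bessel function $j_\pi$ on the open Bruhat cell \cite{Ba01}. Its role in the Kuznetsov formula is that of the character in the Selberg trace formula. In the $p$-adic case, the germ expansion of Jacquet and Ye \cite{JY99} relates its growth near the boundary of the cell to Kloosterman sums. The trivial bound for these sums \cite{DR98} just fails to give local integrability. Baruch \cite{Ba04} proved local integrability for $\GL(3)$. Miao \cite{Mi22} treated $\GL_n(\mathbb Q_p)$ by the method of Stevens \cite{St87}, saving $1/(4n^2-18n+22)$ in the exponent of the trivial bound. Blomer and Man \cite{BM24} and Linn \cite{Li24} also obtained savings of order $1/n^2$. Recently Cai, Chai, Liu and Yang \cite{CCLY26}, building on \cite{CCL26,CLYY26}, proved a power saving and local integrability for all split $p$-adic groups. For $\GL_n(\mathbb R)$, Buttcane \cite{Bu23} set out a conjectural theory of Bessel functions, and Kim \cite{Ki26} proved the convergence of the oscillatory integrals proposed there for the principal series.

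The bounds for $j_\pi$ obtained from germ expansions concern one representation at a time. The neighbourhood of the boundary on which the expansion holds depends on $\pi$, and so does the constant. The analogous question of uniformity for characters is studied in \cite{KST16}.

The main result of this paper is an analogue of \eqref{landau} for every split group over every local field of characteristic zero, archimedean or not. Put $J_\pi(t)=\delta^{1/2}(t)j_\pi(w_0t)$ for $t$ in the split torus, so that the trivial bound is a power of a logarithm. Theorem \ref{main} states that
\[
|J_\pi(t)|\ll L(t)^{d}\max(\fc(\pi),Q(t))^{-\eta}
\]
for all tempered generic $\pi$. Here $\fc(\pi)$ measures the depth or the infinitesimal character, $Q(t)$ is the size of the argument, and $L(t)$ is logarithmic. The exponent $\eta>0$ and the constant depend only on the group. No classification of representations is used, and there is no condition on the residue characteristic.

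It follows that one locally integrable function dominates all tempered Bessel functions, and that they tend to zero at a power rate as $\pi\to\infty$. For $\GL(n)$ we obtain an explicit exponent of the best possible order (Theorem \ref{gln}). In the normalization of \cite{Mi22}, it gives the saving $1/(4n-4)$ for long element Kloosterman sums, at every level.

The proof has two ideas. First, the numbers $J_\pi(t)$ are the spectral values of one operator $A_t$ on $L^2(N\bs G,\psi^{-1})$. Second, restriction to the opposite Borel subgroup $\bar B$ turns $A_t$ into convolution with an explicit oscillating measure on $\bar B$. This measure is carried by the geometric crystal of \cite{BK07}, and it is a product of rank one pieces coupled by a Laurent polynomial phase.

Integrals of \emph{characters} of $\bar B$ against this measure go back to Givental \cite{Gi97} and Rietsch \cite{Ri08}. They describe the principal series, and Kim \cite{Ki26} proves convergence for related integrals by Newton polytopes and van der Corput estimates. Our point is that the \emph{regular representation} of $\bar B$ controls the whole tempered dual of $G$, discrete series included. For $\GL(n)$ we save in many variables at once, as is done with the Weil bound in \cite{BM24,Li24}.

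The paper is organized as follows. Section 2 defines the Bessel functions and states the theorems. Section 3 reduces them to estimates for $A_t$. Section 4 recalls the results of Berenstein and Kazhdan and computes $A_t$. Section 5 treats the rank one operators, and Section 6 completes the proof of Theorem \ref{main}. Section 7 gives applications. The Appendix proves the sharper bound for $\GL(n)$.

\section{Bessel functions for split groups}

Let $F$ be a local field of characteristic zero with its normalized absolute value. Fix a nontrivial unitary character $\psi_F$ of $F$ and an element $\varpi$ with $0<|\varpi|<1$. If $F$ is $p$-adic, we take $\psi_F$ of conductor $\CO_F$ and $\varpi$ a uniformizer. Write $d^\times c=dc/|c|$.

Let $G$ be the group of $F$-points of a split connected reductive group which is not a torus. Fix opposite Borel subgroups $B=TN$ and $\bar B=T\bar N$, with simple roots $\alpha_1,\dots,\alpha_r$ and a pinning $\varphi_i:\SL_2\to G$. Let $\delta$ be the modulus character of $B$ and $d=\dim N$. Put
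\[
x_i(c)=\varphi_i\begin{pmatrix}1&c\\0&1\end{pmatrix},\qquad
\bar s_i=\varphi_i\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
w_0=\bar s_{i_1}\cdots\bar s_{i_d},
\]
where $(i_1,\dots,i_d)$ is any reduced word for the longest Weyl element. Define $i^*$ by $w_0\alpha_i=-\alpha_{i^*}$. Let $\chi_i:N\to F$ be the coordinate along $x_i$, and put $\chi=\sum_i\chi_i$ and $\psi=\psi_F\circ\chi$. We normalize measures by
\begin{gather*}
du=dc_1\cdots dc_d\quad\text{for}\quad w_0u=\bar s_{i_1}x_{i_1}(c_1)\cdots \bar s_{i_d}x_{i_d}(c_d),\\
dg=\delta(t)\,du_1\,dt\,du_2\quad\text{for}\quad g=u_1w_0tu_2 .
\end{gather*}
For $t\in T$ put
\[
q_i=\alpha_i(t)^{-1},\qquad Q(t)=\max_i|q_i|,\qquad L(t)=\log\big(3+\max_\alpha|\alpha(t)|\big),
\]
the last maximum being over all roots. Unless indicated, implied constants depend only on $G$, $F$ and these choices.

Let $\Xi$ be Harish-Chandra's function and $\sigma\geq1$ a logarithmic norm on $G$. The weak Schwartz space $\mathcal C^w(G)$ consists of the uniformly smooth functions whose two-sided derivatives are all $O(\Xi\sigma^e)$, for some fixed $e$. It contains the smooth matrix coefficients of tempered representations. We use the following known results. For (a), see \cite[\S7.1 and Appendix B]{BP20} and \cite[\S2.14]{BP21}. For (b), see \cite[\S6.3]{SV17} and \cite[\S2]{LM15}.

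\begin{thm}\label{reg}
\textup{(a)} The integral $\int_N\Xi(u)\sigma(u)^e(1+|\chi(u)|)^{-1}du$ converges for every $e$. The functional $\Phi\mapsto\int_N\Phi(u)\psi(u)^{-1}du$ on $C_c^\infty(G)$ has a unique continuous extension $\int_N^*$ to $\mathcal C^w(G)$.

\textup{(b)} Let $\pi$ be irreducible and tempered. There is a $\psi$-Whittaker functional $\ell$, nonzero exactly when $\pi$ is generic, such that for smooth vectors
\[
\int_N^*\langle\pi(u)v,v'\rangle\psi(u)^{-1}du=\ell(v)\overline{\ell(v')}.
\]
\end{thm}

Let $\ell^*$ be the generalized vector with $\langle v,\ell^*\rangle=\ell(v)$. The Bessel distribution is
\[
B_\pi(f)=\ell(\pi(f)\ell^*)=\int_N^*\tr(\pi(f)\pi(u))\psi(u)^{-1}du .
\]
By \cite{Ba01}, on the open cell $Nw_0TN$ it is given by a smooth function $j_\pi$, and $j_\pi(u_1gu_2)=\psi(u_1u_2)j_\pi(g)$. We put
\[
J_\pi(t)=\delta^{1/2}(t)\,j_\pi(w_0t).
\]

For $p$-adic $F$, this $j_\pi$ is the function used in \cite{Mi22}, defined as in \cite{LM13} by the stable integral $\int_N\ell(\pi(gu)v)\psi(u)^{-1}du=j_\pi(g)\ell(v)$. To see this, integrate in $g$ against a test function $f$ on the open cell. The integrand becomes a matrix coefficient, and Theorem \ref{reg}(b) evaluates its integral as $B_\pi(f)\ell(v)$.

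We define the size $\fc(\pi)\geq1$ as follows. If $F$ is $p$-adic, let $K_m$ be the image in $G$ of the principal congruence subgroup of level $m$ of the simply connected cover of the derived group. Then $\fc(\pi)=|\varpi|^{-m}$ for the least $m\geq1$ with $\pi^{K_m}\neq0$. If $F$ is archimedean, then $\fc(\pi)=1+\|\nu_\pi\|$, where $\nu_\pi$ is the infinitesimal character of $\pi$ on the derived group.

\begin{thm}\label{main}
There is $\eta>0$ such that, for every irreducible tempered generic representation $\pi$ of $G$ and every $t\in T$,
\begin{equation}\label{eqmain}
|J_\pi(t)|\ll L(t)^d\max(\fc(\pi),Q(t))^{-\eta}.
\end{equation}
Moreover, for every $i$ and all $y$ in a fixed neighbourhood of $1$ in $F^\times$,
\begin{equation}\label{holder}
|J_\pi(t\alpha_i^\vee(y))-J_\pi(t)|\ll L(t)^d|y-1|^\eta .
\end{equation}
\end{thm}

\begin{thm}\label{gln}
Let $G=\GL_n(F)$ with $n\geq2$. For every irreducible tempered $\pi$ and every $t\in T$,
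\[
|J_\pi(t)|\ll L(t)^d\,\delta(t)^{\frac1{8(n-1)}}.
\]
No such estimate holds with an exponent larger than $\frac{3}{4(n+1)}$.
\end{thm}

\begin{rmk}
We do not determine the best $\eta$, and we obtain the best order of the saving only for $\GL(n)$. The optimality in Theorem \ref{gln} concerns estimates that are uniform in $\pi$.
\end{rmk}

\section{Reduction of Proof}

\subsection{Reduction Step 1: From all representations to one operator}

Let $\CW$ be the space of continuous functions $W$ on $G$ which have compact support modulo $N$ and satisfy $W(ug)=\psi(u)^{-1}W(g)$. We give it the norm of $L^2(N\bs G)$. For $W,W'\in\CW$ and $h$ in the open cell, put
\[
\Psi_{W,W'}(h)=\int_GW(x)\overline{W'(hx)}\,dx .
\]
For compact $C\subset T$, the set $Nw_0CN\cong N\times C\times N$ is closed in $G$. Hence the integrand has compact support, locally uniformly in $h$. The function $\Psi_{W,W'}$ is continuous and has the same $N\times N$-equivariance as $j_\pi$. Define a sesquilinear form $A_t$ on $\CW$ by
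\[
\langle A_tW,W'\rangle=\delta^{1/2}(t)\Psi_{W,W'}(w_0t).
\]
The following estimates are proved in Section 6.

\begin{thm}\label{op}
Each $A_t$ is a bounded operator on the completion of $\CW$. There is $\eta>0$ such that, for $y$ near $1$,
\[
\|A_t\|\ll L(t)^d\max(1,Q(t))^{-\eta},\qquad
\|A_{t\alpha_i^\vee(y)}-A_t\|\ll L(t)^d|y-1|^\eta .
\]
\end{thm}

Granting this, we may form $A_\phi=\int_T\phi(t)A_t\,dt$ for $\phi\in C_c^\infty(T)$.

\begin{prop}\label{transfer}
With $\pi$ running over the irreducible tempered generic representations,
\[
\sup_\pi\Big|\int_T\phi(t)J_\pi(t)\,dt\Big|=\sup_{\|W\|=1}|\langle A_\phi W,W\rangle| .
\]
\end{prop}

\begin{proof}
Let $\mathfrak A$ be the reduced $C^*$-algebra of $G$. Its irreducible representations are the irreducible tempered ones \cite{CHH88}. Let $f_1,f_2\in C_c^\infty(G)$, and let $\epsilon_g$ be the point mass at $g$. Majorizing $|f_1|$ and $|f_2|$ by spherical functions of compact support gives $\|f_2^**\epsilon_g*f_1\|_{\mathfrak A}\ll_{f_1,f_2}\Xi(g)$. The same holds for derivatives in $g$.

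Choose cut-offs $\theta_R\in C_c^\infty(G)$, uniformly smooth with bounded derivatives, and equal to $1$ where $\sigma\leq R$. The unit ball of $\mathfrak A^*$ maps the function $g\mapsto f_2^**\epsilon_g*f_1$ to a bounded subset of $\mathcal C^w(G)$. By Theorem \ref{reg}(a), the limit
\[
[f_2,f_1]=\lim_{R\to\infty}\int_N\theta_R(u)\psi(u)^{-1}\,f_2^**\epsilon_u*f_1\,du
\]
therefore exists in the norm of $\mathfrak A$, and $[f_2,f_1]^*=[f_1,f_2]$. By Theorem \ref{reg}(b), it acts in an irreducible tempered $\pi$ by
\begin{equation}\label{rankone}
v\longmapsto\ell(\pi(f_1)v)\,\pi(f_2^*)\ell^* .
\end{equation}
In the left regular representation it sends $\xi\in C_c(G)$ to $f_2^**W$, where
\begin{equation}\label{Wdef}
W(g)=\int_N\psi(u)^{-1}(f_1*\xi)(u^{-1}g)\,du\in\CW .
\end{equation}

For $f$ supported in the open cell, put
\[
\phi_f(t)=\delta^{1/2}(t)\iint f(u_1w_0tu_2)\psi(u_1u_2)\,du_1du_2 .
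\]
Then $B_\pi(f)=\int\phi_fJ_\pi\,dt$ and $\int f\,\Psi_{W,W}\,dg=\langle A_{\phi_f}W,W\rangle$. Suppose first that $f=f'*f''$, where the product of the two supports lies in the open cell. Set
\[
P=[f_1,f_1],\qquad Z=[f_1,f']\,[f''^*,f_1].
\]
By \eqref{rankone}, $\pi(P)\geq0$ and $\pi(Z)=B_\pi(f)\pi(P)$. In the regular representation, with $W$ as in \eqref{Wdef},
\[
\langle P\xi,\xi\rangle=\|W\|^2,\qquad
\langle Z\xi,\xi\rangle=\langle f''*W,f'^**W\rangle_{L^2(G)}=\langle A_{\phi_f}W,W\rangle .
\]
The last step is Fubini's theorem, which applies by the condition on the supports.

For $M\geq0$, consider the condition that $MP-\mathrm{Re}(zZ)\geq0$ in $\mathfrak A$ for all $|z|=1$ and all $f_1$. Tested in the irreducible representations, it says that $|B_\pi(f)|\leq M$ for all generic $\pi$. Tested in the regular representation, it says that $|\langle A_{\phi_f}W,W\rangle|\leq M\|W\|^2$ for the functions \eqref{Wdef}, which are dense. This proves the proposition for $\phi=\phi_f$.

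Every $\phi$ equals $\phi_f$ for some $f$. As $f''$ runs through an approximate identity, $\phi_{f*f''}\to\phi_f$ uniformly, with supports in a fixed compact set. The right side of the proposition is a seminorm in $\phi$ that is continuous for this convergence. Passing to the limit for each $\pi$ shows that the left side is at most the right side for all $\phi$. The left side is then continuous too, and equality follows.
\end{proof}

Let $\phi$ approach a point mass, or a difference of two point masses. We see that a continuous bound for $\|A_t\|$ or $\|A_{th}-A_t\|$ is also a bound for $|J_\pi(t)|$ or $|J_\pi(th)-J_\pi(t)|$. Conversely, the norm of an operator is at most twice its numerical radius. So for continuous $M$,
\begin{equation}\label{converse}
|J_\pi(t)|\leq M(t)\ \text{ for all }\pi,t\quad\Longrightarrow\quad\|A_t\|\leq2M(t).
\end{equation}

\subsection{Reduction Step 2: The size of the representation}

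\begin{prop}\label{red}
Theorem \ref{op} implies Theorem \ref{main}.
\end{prop}

\begin{proof}
Step 1 gives \eqref{holder}, and gives \eqref{eqmain} with $1$ in place of $\fc=\fc(\pi)$. Since we may decrease $\eta$, it remains to treat the case where $\fc$ is large and $Q(t)\leq\fc^{\varepsilon}$, for a small fixed $\varepsilon>0$. We show that a short average of $J_\pi$ around $t$ is small, and then apply \eqref{holder}.

Let $F$ be $p$-adic, and write $\fc=|\varpi|^{-m-1}$. Then $\pi^{K_m}=0$, so $\int_{K_m}j_\pi(w_0tk)\,dk=0$. Use the Iwahori factorization $k=\bar uhu$. We have $\psi(u)=1$. Also $\psi(w_0t\bar ut^{-1}w_0^{-1})=1$, because $Q(t)\leq|\varpi|^{-m}$. Hence $J_\pi(th)$ has mean zero over $h\in\prod_i\alpha_i^\vee(1+\varpi^m\CO_F)$. By \eqref{holder}, $|J_\pi(t)|\ll L(t)^d|\varpi|^{m\eta}$, as required.

Let $F$ be archimedean. Fix elements $z$ of the centre of the enveloping algebra of the derived group whose Harish-Chandra images are homogeneous generators of the invariants. One of them, of degree $e\geq1$ say, has an eigenvalue $\nu$ on $j_\pi$ with $|\nu|\gg\fc^e$. Write $z$ in a Poincar\'e--Birkhoff--Witt basis in the order $\bar{\mathfrak n},\mathfrak t,\mathfrak n$. The equivariance of $j_\pi$ gives $DJ_\pi=\nu J_\pi$, where $D$ is a fixed differential operator of order at most $e$ along the derived torus. Its coefficients are polynomials in the real and imaginary parts of the $q_i$.

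Let $\mu$ be a standard smooth probability measure on the derived torus, supported within distance $\fc^{-1/2}$ of $1$. Integration by parts, together with the bound $J_\pi\ll L^d$ already proved, gives
\[
\int J_\pi(th)\,d\mu(h)\ll\fc^{-e}\,\fc^{e/2}\,(1+Q(t))^{O(1)}L(t)^d\ll\fc^{-1/4}L(t)^d
\]
if $\varepsilon$ is small. By \eqref{holder}, the left side differs from $J_\pi(t)$ by $O(L(t)^d\fc^{-\eta/2})$.
\end{proof}

\section{Summary of Berenstein and Kazhdan's results}

\subsection{The potential}

Put
\begin{equation}\label{xminus}
x_{-i}(c)=\varphi_i\begin{pmatrix}c^{-1}&0\\1&c\end{pmatrix}=x_i(c^{-1})\,\bar s_i\,x_i(c).
\end{equation}
Fix a reduced word $(i_1,\dots,i_d)$ for $w_0$. For $c\in(F^\times)^d$ write
\[
b(c)=x_{-i_1}(c_1)\cdots x_{-i_d}(c_d)=u_1(c)\,w_0\,u_2(c),\qquad u_1(c),u_2(c)\in N.
\]
The map $b$ is an open embedding into $\bar B\cap Nw_0N$ \cite[\S4]{BZ01}. The $2r$ functions $\chi_i(u_1(c))$ and $\chi_i(u_2(c))$ are regular, so they are Laurent polynomials in $c$. The \emph{potential} is
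\[
\CF_t(c)=\chi(u_1(c))+\sum_iq_i\,\chi_i(u_2(c)).
\]
It is the sum of the values of $\chi$ on the two unipotent factors of $b(c)t\in Nw_0tN$.

Berenstein and Kazhdan \cite[Main Theorem 6.15]{BK07} prove that the tropicalization of the potential cuts out the crystal bases of the dual group. We need only the case of highest weight zero, where the crystal is a single point.

\begin{thm}[\cite{BK07}]\label{BK}
Let $\mathcal M\subset\mathbb Z^d$ be the set of exponents occurring in $\CF_1$. If $\kappa\in\mathbb Z^d$ satisfies $\langle m,\kappa\rangle\geq0$ for all $m\in\mathcal M$, then $\kappa=0$.
\end{thm}

For $h\in T$ write $h^{w_0}=w_0^{-1}hw_0$. By \eqref{xminus}, $h\,x_{-i}(c)=x_{-i}(c/\alpha_i(h))\,s_i(h)$. Therefore
\begin{equation}\label{scale}
h\,b(c)=b(\tilde c)\,h^{w_0},
\end{equation}
where each $\tilde c_j/c_j$ is a character of $h$.

\begin{lem}\label{terms}
\textup{(a)} None of the $2r$ Laurent polynomials above has a constant term, and no monomial occurs in two of them.

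\textup{(b)} If $i_1=i$, then $c_1^{-1}$ and $\pm q_{i^*}c_1$ are terms of $\CF_t$.
\end{lem}

\begin{proof}
(a) Under $c\mapsto\tilde c$, the function $\chi_i(u_1)$ is multiplied by $\alpha_i(h)$, and $\chi_i(u_2)$ by $\alpha_{i^*}(h)^{-1}$. These $2r$ characters are distinct and nontrivial.

(b) Write $x_{-i_2}(c_2)\cdots x_{-i_d}(c_d)=v\,\bar s_i^{-1}w_0\,v'$, with $v\in\ker\chi_i$ and $v'\in N$. The element $x_{-i}(c_1)$ normalizes $\ker\chi_i$. By \eqref{xminus},
\[
b(c)=\tilde v\,x_i(c_1^{-1})\,w_0\,x_{i^*}(\pm c_1)\,v',\qquad\tilde v\in\ker\chi_i .
\]
Since $v'$ does not depend on $c_1$, the claim follows.
\end{proof}

\subsection{An explicit formula for $A_t$}

Restriction to $\bar B$ identifies the completion of $\CW$ with $L^2(\bar B)$, for a right Haar measure. Let $\lambda$ be the unitary left regular representation on this space. If $b\in\bar B$ has torus part $a$, then
\[
(\lambda(b)^*W)(x)=\delta(a)^{-1/2}W(bx).
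\]

\begin{prop}\label{formula}
For $W,W'\in\CW$,
\[
\langle A_tW,W'\rangle=\int_{(F^\times)^d}\psi_F(-\CF_t(c))\,\langle\lambda(b(c)t)W,W'\rangle\,d^\times c ,
\]
and the integral converges absolutely.
\end{prop}

\begin{proof}
If $\Phi$ is left $N$-invariant, so is $g\mapsto\int_F\Phi(\bar s_ix_i(c)g)\,dc$. By \eqref{xminus}, this function equals $\int_F\Phi(x_{-i}(c)g)\,dc$. Applying this $d$ times gives
\[
\int_N\Phi(w_0u)\,du=\int\Phi(b(c))\,dc_1\cdots dc_d .
\]
We use this with $\Phi(g)=\psi(u_1)^{-1}\psi(t^{-1}ut)^{-1}\overline{W'(gtx)}$ for $g=u_1w_0u$. Then
\begin{align*}
\Psi_{W,W'}(w_0t)&=\int_{\bar B}W(x)\int_N\psi(u)^{-1}\overline{W'(w_0tux)}\,du\,dx\\
&=\delta(t)^{-1}\int\psi_F(-\CF_t(c))\int_{\bar B}W(x)\overline{W'(b(c)tx)}\,dx\,dc .
\end{align*}
The torus part $a$ of $b(c)t$ satisfies $\delta(a)^{1/2}=\delta(t)^{1/2}\prod_j|c_j|^{-1}$, which gives the formula. The same computation with absolute values proves convergence.
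\end{proof}

\section{Estimating operators in rank one}

Fix $V\in C_c^\infty(F^\times)$ with $V\geq0$ and $\sum_{j\in\mathbb Z}V(\varpi^{-j}c)=1$. In this section $\Phi(z)=\sum_{|m|\leq D}a_mz^m$ is a Laurent polynomial, and $|\Phi|=\max_{m\neq0}|a_m|$. Constants may depend on $D\geq1$. Put
\[
\theta=\tfrac14\ \text{ if }D=1,\qquad\theta=\tfrac1{8D}\ \text{ if }D\geq2 .
\]

We use the standard sublevel estimate. Consider a polynomial of bounded degree, in boundedly many variables, whose largest coefficient has absolute value $1$. In a fixed compact set, it is at most $\varepsilon$ in absolute value on a set of measure $O(\varepsilon^{\gamma})$, with $\gamma>0$. In one variable, $\gamma$ may be taken to be the reciprocal of the degree.

We also use the van der Corput estimate
\begin{equation}\label{vdc}
\int\psi_F(\Phi(z))\,\omega(z)\,dz\ll|\Phi|^{-2\theta},
\end{equation}
for $\omega$ in a bounded subset of $C_c^\infty(F^\times)$. To prove it, cut the support into discs of radius comparable to $|\Phi|^{-1/2}$. On each disc the nonlinear part of $\Phi$ can be absorbed into the amplitude. Integration by parts, or orthogonality of characters, bounds the integral by that of $(1+|\Phi'(z)||\Phi|^{-1/2})^{-2}$ over a fixed compact subset of $F^\times$. There the set where $|\Phi'|\leq\varepsilon|\Phi|$ has measure $O(\varepsilon^{1/2D})$. If $D=1$ it has measure $O(\varepsilon)$, because $z^2\Phi'=a_1z^2-a_{-1}$. This gives \eqref{vdc}.

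Let $H$ be the lower triangular subgroup of $\SL_2(F)$, with elements $\beta(a,x)=\left(\begin{smallmatrix}a^{-1}&0\\x&a\end{smallmatrix}\right)$. For a unitary representation $\tau$ of $H$, put
\[
S(\Phi,a,x)=\int_{F^\times}V(c)\,\psi_F(\Phi(c))\,\tau(\beta(ac,x))\,d^\times c .
\]

\begin{lem}\label{rank1}
Uniformly in $\tau$, $\Phi$, $a$ and $x$:

\textup{(a)} $\|S(\Phi,a,x)\|\ll(1+|\Phi|)^{-\theta}$;

\textup{(b)} $\|S(\Phi,a,x)-S(\Phi,a,1)\|\ll|x-1|^{\theta/2}$ for $x$ near $1$.
\end{lem}

\begin{proof}
Since $H$ is amenable, it suffices to treat the regular representation. This is a direct integral, over $\mu\in F$, of the representations on $L^2(F^\times,d^\times z)$ given by
\[
(\tau_\mu(\beta(a,x))\xi)(z)=\psi_F(\mu z^2ax)\,\xi(za).
\]
After composing with a dilation and renaming $\mu$, the operator $S$ has kernel $V(z'/z)\psi_F(\Phi(z'/z)+\mu xzz')$. Insert the partition of unity $V(\varpi^{-j}z)$. The pieces have boundedly overlapping supports in each variable, so it suffices to bound them separately. After rescaling and renaming $\mu$ again, each piece has kernel
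\[
K(z,z')=V(z)V(z'/z)\,\psi_F\big(\Phi(z'/z)+\mu xzz'\big).
\]
We claim that
\begin{equation}\label{Kbound}
\|K\|\ll(1+|\Phi|+|\mu x|)^{-\theta}.
\end{equation}
Clearly $\|K\|\ll1$. The kernel of $KK^*$ at $(z_1,z_2)$ is an integral of the form \eqref{vdc} in $z'$. In its phase, the coefficient of $z'^m$ is
\[
a_m(z_1^{-m}-z_2^{-m})\quad(m\neq1),\qquad
(z_1-z_2)\Big(\mu x-\frac{a_1}{z_1z_2}\Big)\quad(m=1).
\]
Since $2\theta<1$, the function $|z_1^m-z_2^m|^{-2\theta}$ has a bounded integral in either variable. Schur's test gives $\|K\|\ll|a_m|^{-\theta}$ for $m\neq0,1$. It also gives $\|K\|\ll|\mu x|^{-\theta}$ when $|\mu x|$ exceeds a large multiple of $|a_1|$. In the phase for $K^*K$ at $(z_1',z_2')$, the coefficient of $z^{-1}$ is $a_1(z_2'-z_1')$. Hence $\|K\|\ll|a_1|^{-\theta}$ as well. This proves \eqref{Kbound}, and with it (a).

For (b), note that $|\psi_F(z)-1|\ll|z|^{1/2}$ for every $F$. If $|\mu|\leq|x-1|^{-1/2}$, the kernels for $x$ and for $1$ differ by $O(|x-1|^{1/4})$. Otherwise both have norm $O(|x-1|^{\theta/2})$ by \eqref{Kbound}.
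\end{proof}

\section{Proof of the uniform bound}

For $\kappa\in\mathbb Z^d$ define
\[
A_{t,\kappa}=\int\prod_{j}V(\varpi^{-\kappa_j}c_j)\;\psi_F(-\CF_t(c))\,\lambda(b(c)t)\,d^\times c .
\]
By Proposition \ref{formula}, $A_t=\sum_\kappa A_{t,\kappa}$ as a form on $\CW$. Let $R(\kappa)$ be the maximum of $1$ and the absolute values of the terms of $\CF_t$ at $c=\varpi^\kappa$.

\begin{lem}\label{count}
For $Y\geq1$ and $\varepsilon>0$,
\[
\sum_\kappa\max(R(\kappa),Y)^{-\varepsilon}\ll_\varepsilon(L(t)+\log Y)^d\,Y^{-\varepsilon}.
\]
\end{lem}

\begin{proof}
The cone in Theorem \ref{BK} is rational, so it is zero in $\mathbb R^d$ too. Thus $\max_{m\in\mathcal M}(-\langle m,\kappa\rangle)\gg\|\kappa\|$. By Lemma \ref{terms}(a), every $m\in\mathcal M$ occurs in $\CF_t$, and the logarithm of the absolute value of its coefficient is $O(L(t))$. Hence $\|\kappa\|\ll\log R(\kappa)+L(t)$. The number of $\kappa$ with $R(\kappa)\leq X$ is therefore $O((L(t)+\log X)^d)$. Now sum dyadically over $X\geq Y$.
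\end{proof}

\begin{lem}\label{shell}
There is $\theta'>0$ such that $\|A_{t,\kappa}\|\ll R(\kappa)^{-\theta'}$.
\end{lem}

\begin{proof}
The norm is $O(1)$, so we may assume that $R=R(\kappa)$ is large. Replace each $c_j$ by $\varpi^{\kappa_j}c_j$. Choose a term of size $R$. By Lemma \ref{terms}(a), some variable $c_j$ occurs in it with an exponent $m\neq0$.

Fix the other variables. The integral over $c_j$ is an operator $S(\Phi,\varpi^{\kappa_j},1)$ for $\tau=\lambda\circ\varphi_{i_j}$, multiplied on both sides by unitary operators. By Lemma \ref{rank1}(a), its norm is $O((1+|a_m|)^{-\theta})$. Here $a_m$ is the coefficient of $c_j^m$ in the phase. It is a Laurent polynomial of bounded degree in the other variables, whose largest coefficient has size $R$. By the sublevel estimate, $|a_m|\geq R^{1/2}$ outside a set of measure $O(R^{-\gamma/2})$. Integrating over the other variables proves the lemma.
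\end{proof}

\begin{proof}[Proof of Theorem \ref{op}]
The form $A_t$ does not depend on the reduced word, and every simple reflection begins some reduced word for $w_0$. Choose $i$ with $|q_{i^*}|=Q(t)$, and take $i_1=i$. The two terms in Lemma \ref{terms}(b) have product $\pm q_{i^*}$. Hence $R(\kappa)\geq Q(t)^{1/2}$ for every $\kappa$. Lemmas \ref{count} and \ref{shell}, with $Y=\max(1,Q(t))^{1/2}$, give the first estimate.

For the second, it suffices to compare $A_t$ with $A_{t'}$, where $t'=h^{w_0}t$ and $h=\alpha_i^\vee(y)$. Take $i_1=i$. In the integral for $A_{t'}$, use \eqref{scale} to replace $b(\tilde c)t'$ by $h\,b(c)t$, and then replace $c_1$ by $yc_1$. Both substitutions preserve $d^\times c$. Since
\[
\alpha_i^\vee(y)\,x_{-i}(yc_1)=\varphi_i(\beta(c_1,y^{-1})),
\]
the integral for $A_{t'}$ now differs from that for $A_t$ in only two ways:
\begin{itemize}
\item the first factor $\beta(c_1,1)$ becomes $\beta(c_1,y^{-1})$;
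\item each term of $\CF_t$ is multiplied by a power of $y$ with bounded exponent.
\end{itemize}
Decompose this integral as $\sum_\kappa A'_\kappa$ by the same partition of unity. The proof of Lemma \ref{shell} gives $\|A'_\kappa\|\ll R(\kappa)^{-\theta'}$. On the other hand, we may first restore the phase and then apply Lemma \ref{rank1}(b) in the variable $c_1$. This gives
\[
\|A'_\kappa-A_{t,\kappa}\|\ll(R(\kappa)|y-1|)^{1/2}+|y-1|^{\theta/2}.
\]
Put $Y=|y-1|^{-1/2}$. Using the last bound when $R(\kappa)\leq Y$, and the individual bounds otherwise, we obtain
\[
\|A'_\kappa-A_{t,\kappa}\|\ll\max(R(\kappa),Y)^{-\min(\theta,\theta')}.
\]
Lemma \ref{count} completes the proof.
\end{proof}

By Proposition \ref{red}, Theorem \ref{main} follows.

\section{Applications of Theorem \ref{main}}

Our first application is a uniform regularity theorem. For a fixed representation of a $p$-adic group, regularity is due to \cite{Mi22,CCL26,CCLY26}.

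\begin{cor}\label{regular}
There is $\eta>0$ such that, for every compact $\Omega\subset G$ and every irreducible tempered generic $\pi$,
\[
|j_\pi(g)|\ll_\Omega\fc(\pi)^{-\eta}\,\delta(t)^{-1/2+\eta}\qquad(g\in\Omega\cap Nw_0tN).
\]
The right side is a locally integrable function of $g$, and $B_\pi(f)=\int_Gf(g)j_\pi(g)\,dg$ for all $f\in C_c^\infty(G)$. In particular, if $f$ is supported in $\Omega$, then
\[
|B_\pi(f)|\ll_\Omega\fc(\pi)^{-\eta}\,\|f\|_\infty .
\]
\end{cor}

\begin{proof}
For a dominant character $\omega$ of $T$, the function $g\mapsto\omega(t)$ is a matrix coefficient of an algebraic representation, so it is bounded on $\Omega$. Apply this to multiples of the fundamental weights $\omega_i$, and note that $\prod_i|\omega_i(t)|=\delta(t)^{1/2}$. It follows that on $\Omega$ we have $\delta(t)\ll1$ and $L(t)\ll1+|\log\delta(t)|$. Also $\delta(t)^{-1}\leq\max(1,Q(t))^{O(1)}$. The first bound now follows from \eqref{eqmain}.

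The integral of $\delta(t)^{-1/2+\eta}$ against a function in $C_c(G)$ is the standard intertwining integral $\int_N\Phi(w_0u)\,du$ of a vector $\Phi\in\mathrm{Ind}_B^G\delta^\eta$. It converges because $\eta>0$.

It remains to exclude a part of $B_\pi$ supported outside the open cell. For $p$-adic $F$, this is \cite[Theorem 1.2]{CCLY26}. Let $F$ be archimedean. We use the torus averaging that underlies Theorem \ref{reg}(a). Let $a(y)=(2\rho^\vee)(y)$, where $2\rho^\vee$ is the sum of the positive coroots. For $\varphi\in C_c^\infty(F^\times)$ put
\[
f^\varphi(g)=\int\varphi(y)f(a(y)^{-1}ga(y))\,d^\times y,\qquad
\tilde\varphi(x)=\int\varphi(y)\delta(a(y))\psi_F(-y^2x)\,d^\times y .
\]
The function $\tilde\varphi$ is rapidly decreasing. The identity $\int_N^*\Phi^\varphi\psi^{-1}du=\int_N\Phi(u)\tilde\varphi(\chi(u))\,du$ holds on $C_c^\infty(G)$, hence on $\mathcal C^w(G)$ by continuity. If $\Theta$ is the character of $\pi$, we obtain
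\begin{equation}\label{smoothed}
B_\pi(f^\varphi)=\int_N\tilde\varphi(\chi(u))\int_Gf(g)\Theta(gu)\,dg\,du .
\end{equation}
Since $\pi$ is tempered, Harish-Chandra's estimates \cite{HC66} give $\int_G|\Theta|\,\Xi\,\sigma^{-e}dg<\infty$ for large $e$. Enlarge $\Omega$ so that it is bi-invariant under the maximal compact subgroup $K$. By conjugation invariance,
\[
\int_\Omega|\Theta(gu)|\,dg=\int_G|\Theta(g)|\int_K1_\Omega(gku^{-1})\,dk\,dg\ll_{\pi,\Omega}\Xi(u)\sigma(u)^e .
\]
Indeed, the inner integral is $\ll\int_K\Xi(gku^{-1})dk=\Xi(g)\Xi(u)$, and it vanishes unless $\sigma(g)\ll\sigma(u)$.

By Theorem \ref{reg}(a), the double integral \eqref{smoothed} converges absolutely. So $f\mapsto B_\pi(f^\varphi)$ is given by a locally integrable function. The same is true of $f\mapsto\int f^\varphi j_\pi$. The two agree on the open cell, which is stable under conjugation by $T$ and has a complement of measure zero. Hence they are equal. Finally, let $\varphi$ tend to the point mass at $1$.
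\end{proof}

The second application concerns the geometric side of the Kuznetsov formula. For $f\in C_c(G)$, the long element term and the diagonal term are
\[
I(t,f)=\iint f(u_1w_0tu_2)\psi(u_1u_2)\,du_1du_2,\qquad I_0(f)=\int_Nf(u)\psi(u)\,du .
\]
For every positive definite test function $f_1*f_1^*$, the normalized long element term is smaller than the diagonal term by a fixed power of the argument.

\begin{cor}\label{kloos}
For all $f_1,f_2\in C_c(G)$ and $t\in T$,
\[
\delta^{1/2}(t)\,|I(t,f_1*f_2^*)|\ll L(t)^d\max(1,Q(t))^{-\eta}\,I_0(f_1*f_1^*)^{1/2}I_0(f_2*f_2^*)^{1/2}.
\]
For $G=\GL_n(F)$, the factor $\max(1,Q(t))^{-\eta}$ may be replaced by $\delta(t)^{1/(8n-8)}$.
\end{cor}

\begin{proof}
Put $W_j(x)=\int_N\psi(u)f_j(ux)\,du\in\CW$. Unfolding gives $\|W_j\|^2=I_0(f_j*f_j^*)$ and $\delta^{1/2}(t)I(t,f_1*f_2^*)=\overline{\langle A_tW_2,W_1\rangle}$. Apply Theorem \ref{op}, or Proposition \ref{glnop} below.
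\end{proof}

For example, let $K'$ be any open subgroup of $\GL_n(\mathbb Z_p)$, and let
\[
Kl(t)=\sum\psi(u_1u_2),
\]
where the sum runs over the classes of $u_1w_0tu_2\in K'$ modulo $N\cap K'$ on both sides. Suppose that the diagonal entries of $t$ have valuations $a_1,a_2-a_1,\dots,-a_{n-1}$ with $a_i\geq0$. Put $a=\sum a_i$, so that $\delta(t)=p^{-2a}$. Taking $f_1=f_2=1_{K'}$ gives
\[
|Kl(t)|\ll_{n,p}[N(\mathbb Z_p):N\cap K']\,(1+a)^d\,p^{\left(1-\frac1{4n-4}\right)a}.
\]

\appendix

\section{$\GL(n)$ Kloosterman Integrals}

Let $G=\GL_n(F)$, and use the reduced word
\[
(1,2,\dots,n-1)(1,2,\dots,n-2)\cdots(1).
\]
Let $c_{k,i}$ be the variable of the letter $i$ in the $k$-th bracket, so that $k,i\geq1$ and $k+i\leq n$. Put $c_{k,0}=1$. We call $i$ the \emph{row} of $c_{k,i}$. The following is Givental's potential \cite{Gi97}; we include its verification in our conventions.

\begin{lem}\label{givental}
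$\displaystyle\CF_t(c)=\sum_{k+i\leq n}\Big(\frac{c_{k,i-1}}{c_{k,i}}+q_{n-k}\frac{c_{k,i}}{c_{k+1,i-1}}\Big)$, with $k,i\geq1$.
\end{lem}

\begin{proof}
We have $b=E\cdot\diag(b',1)$, where $b'=u_1'w_0'u_2'$ is the corresponding element of $\GL_{n-1}$. The matrix $E$ is lower bidiagonal, with subdiagonal entries $1$ and diagonal entries $e_i=c_{1,i-1}/c_{1,i}$, where $c_{1,n}=1$.

Let $v'\in N$ be bidiagonal with superdiagonal $e_2,\dots,e_n$, and let $s=\bar s_1\cdots\bar s_{n-1}$. Then $E=vsv'$, where $v\in N$ differs from the identity only in its first row and $v_{12}=e_1$. Since $s\,\diag(g,1)=\diag(1,g)\,s$, we obtain
\[
\chi(u_1)=e_1+\dots+e_{n-1}+\chi(u_1'),\qquad\chi_i(u_2)=\chi_i(u_2')\quad(i\leq n-2).
\]
The first column of $b^{-1}$ is the last column of $u_2^{-1}$ up to sign. Thus $\chi_{n-1}(u_2)=-(b^{-1})_{n-1,1}/(b^{-1})_{n,1}$. Inverting the bidiagonal factors gives
\[
(E^{-1})_{i,1}=(-1)^{i-1}c_{1,i},\qquad(b'^{-1})_{n-1,i}=(-1)^{n-1-i}/c_{2,i-1}.
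\]
Hence $\chi_{n-1}(u_2)=\sum_{i<n}c_{1,i}/c_{2,i-1}$. The lemma follows by induction on $n$.
\end{proof}

Give the two terms indexed by $(k,i)$ the \emph{weights} $n-k-i+1$ and $k$ respectively. The variable $c_{k,i}$ occurs in numerators with total weight $(n-k-i)+k$. It occurs in denominators with total weight $(n-k-i+1)+(k-1)$. Both totals equal $n-i$. Therefore
\begin{equation}\label{flow}
\prod_{\text{terms}}|\text{term}|^{\text{weight}}=\prod_k|q_{n-k}|^{k(n-k)}=\delta(t)^{-1}.
\end{equation}

\begin{prop}\label{glnop}
$\|A_t\|\ll L(t)^d\,\delta(t)^{1/(8n-8)}$.
\end{prop}

\begin{proof}
Fix $\kappa$. Every term of $\CF_t$ contains exactly one variable $c_v$ from an odd row. Let $R_v$ be the maximum of $1$ and the sizes, at $c=\varpi^\kappa$, of the terms containing $c_v$. Put $\Pi=\prod_vR_v$, the product being over the variables in odd rows. Then $\Pi\geq R(\kappa)$. The terms containing $c_v$ have total weight at most $2(n-1)$, so \eqref{flow} gives $\Pi\geq\delta(t)^{-1/(2n-2)}$. By Lemma \ref{count}, it suffices to prove that
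\begin{equation}\label{Pi}
\|A_{t,\kappa}\|\ll\Pi^{-1/4}.
\end{equation}

Rescale all variables by $\varpi^\kappa$, and fix those in even rows. The phase becomes $\sum_v(a_vc_v+b_vc_v^{-1})$. The integral over the odd rows is then an ordered product of unitary operators and of one operator $S$, with $D=1$, for each $v$. By Lemma \ref{rank1}(a), its norm is
\[
\ll\prod_v\big(1+\max(|a_v|,|b_v|)\big)^{-1/4}\ll\Pi^{-1/4}\prod_{R_v>1}|p_v|^{-1/4}.
\]
Here $p_v$ is whichever of $a_v,b_v$ contains the largest term, divided by the coefficient of that term.

Suppose that $v$ is in row $i$. Then $p_v$ is either a monomial of size comparable to $1$, or a binomial $\alpha c'^{\pm1}+\alpha'c''^{\pm1}$ with $\max(|\alpha|,|\alpha'|)=1$. In the second case $c'$ is in row $i-1$ and $c''$ is in row $i+1$, and
\[
\int V(c'')\,|p_v|^{-1/2}\,d^\times c''\ll1
\]
uniformly in $c'$. Each variable of row $i+1$ occurs in at most two of the $p_v$ from row $i$. We integrate over the even rows in decreasing order, using the Cauchy--Schwarz inequality for each variable. This shows that $\prod|p_v|^{-1/4}$ has a bounded integral, and \eqref{Pi} follows.
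\end{proof}

\begin{proof}[Proof of Theorem \ref{gln}]
The upper bound follows from Propositions \ref{transfer} and \ref{glnop}.

For the lower bound, choose $t_0$ with $q_k=k(n-k)$ for all $k$, and put
\[
c^0_{k,i}=\frac{(n-k-i)!}{(n-k)!}.
\]
At $c^0$, each term of $\CF_{t_0}$ equals its weight. The equality of the total weights in numerators and denominators says that $c^0$ is a critical point. In logarithmic coordinates, the Hessian is $\sum(\text{weight})\,m\otimes m$, summed over the exponents $m$ of the terms. This rational matrix is positive definite, so the critical point is nondegenerate over $F$.

Choose $W,W'\in C_c^\infty(\bar B)$ so that $\vartheta(b)=\langle\lambda(b)W,W'\rangle$ is supported close to $b(c^0)t_0$ and is nonzero at that point. For $s\in F^\times$ put $h=\diag(s^{n-1},\dots,s,1)$ and $t_s=h^{w_0}t_0h^{-1}$. By \eqref{scale}, $b(\tilde c)t_s=h\,b(c)t_0\,h^{-1}$ and $\CF_{t_s}(\tilde c)=s\CF_{t_0}(c)$. Hence
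\[
\langle A_{t_s}\lambda(h)W,\lambda(h)W'\rangle=\int\psi_F(-s\CF_{t_0}(c))\,\vartheta(b(c)t_0)\,d^\times c .
\]
By stationary phase, the right side has absolute value $\asymp|s|^{-n(n-1)/4}$ as $|s|\to\infty$. Since $\delta(t_s)\asymp|s|^{-n(n^2-1)/3}$, we obtain
\[
\|A_{t_s}\|\gg\delta(t_s)^{\frac{3}{4(n+1)}}.
\]
Also $L(t_s)\ll\log|s|$. By \eqref{converse}, no larger exponent is possible in Theorem \ref{gln}.
\end{proof}

\end{document}
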